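\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Hh}{\mathbb H}
\newcommand{\MM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A short construction of Feigenbaum Julia sets of positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Avila and Lyubich that a Feigenbaum quadratic polynomial with primitive stationary combinatorics can have a Julia set of positive area, and that the Feigenbaum parameters with Julia sets of positive area form a set of positive Hausdorff dimension. The proof uses no near-parabolic, Siegel or pacman renormalization, and no probabilistic criterion for positive area.
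\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Feigenbaum Julia sets are among the best understood fractals of holomorphic dynamics, and the analogy with Kleinian groups suggested that they have zero area \cite{McM2}. Avila and Lyubich \cite{AL2} showed that this can fail. Their proof combines four renormalization theories with a criterion for positive area from \cite{AL1}. The aim of this paper is to obtain the same result from classical tools.

\subsection{Feigenbaum maps}
Let $P_c(z)=z^2+c$, let $K_c$ be its filled Julia set, and let $\MM$ be the Mandelbrot set. A quadratic-like map is \emph{renormalizable} with period $N\ge2$ if its $N$-th iterate has a quadratic-like restriction around the critical point whose filled Julia set is connected and does not cross its images. The renormalization is \emph{primitive} if these $N$ little Julia sets are disjoint. One always takes the least period. The renormalizable parameters are then organized in maximal \emph{Mandelbrot copies} $\MM'$, which record the \emph{combinatorics}. For $c\in\MM'$ we write $\chi(c)\in\MM$ for the straightening of the renormalization.

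A \emph{Feigenbaum map} is an infinitely renormalizable map with bounded periods and \emph{a priori bounds}, that is, with fundamental annuli of definite modulus on all levels. Its combinatorics is \emph{stationary} if the same copy occurs on every level.

\begin{thm}[\cite{AL2}]\label{main}
Some Feigenbaum quadratic polynomial with primitive stationary combinatorics has a Julia set of positive area.
\end{thm}

\begin{thm}[\cite{AL2}]\label{dim}
The parameters $c$ for which $P_c$ is a Feigenbaum map with Julia set of positive area form a set of positive Hausdorff dimension.
\end{thm}

We derive both from a statement about a single renormalization.

\begin{thm}\label{step}
There is $a\in(0,\pi)$ with the following property. For every $\mu>0$ there are infinitely many primes $N$, each with a maximal primitive copy $\MM'$ of period $N$ and a topological disk $0\in V\subset\D_2$, such that for all $c\in\MM'$:
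\begin{itemize}
\item[(i)] the renormalization is a quadratic-like map $P_c^N:U\to V$ of modulus at least $\mu$, and $P_c^j(U)\cap V=\emptyset$ for $0<j<N$;
\item[(ii)] if $\area K_{\chi(c)}\ge a$, then $\area K_c\ge a$.
\end{itemize}
\end{thm}

\subsection{Earlier work}
The first quadratic Julia sets of positive area are due to Buff and Ch\'eritat \cite{BC2}, who completed a plan of Douady. Dudko and Lyubich \cite{DL1} added Feigenbaum examples of satellite type. All these constructions, like that of \cite{AL2}, must keep the postcritical set of a perturbed Siegel polynomial close to the Siegel disk. In \cite{BC2,AL2} this comes from the Inou--Shishikura theory \cite{IS}, and in \cite{DL1} from the hyperbolicity of pacman renormalization \cite{DLS}. More general control is now available \cite{DL2,Qu} and has led to further examples \cite{QQ}. We prove the case that we need directly (Propositions \ref{persist} and \ref{flower}). To our knowledge that argument is new.

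Several other ideas are borrowed. From \cite{AL2} we take the route from a Siegel parameter through a parabolic one to a primitive copy, the use of a large modulus to get a priori bounds, and the trapping disks. Bounding the area along a sequence of parameters and passing to the limit is the scheme of \cite{BC2}, where escaping orbits are also made to pay a toll near the Siegel disk. Lemma \ref{rotation} is a perturbative form of McMullen's approximate rotation \cite{McM3}. Lemma \ref{speed} is a variant of Ch\'eritat's analysis of parabolic explosion \cite{Ch,BC1,BC2}. The compactness used in \S\ref{coords} is Shishikura's \cite{Sh}.

Besides standard function theory and the Douady--Hubbard theory (\S\ref{ql}), we quote three things: the basic geometry of the golden mean Siegel polynomial (\S\ref{siegel disk}), a consequence of the Yoccoz inequality (\S\ref{speed sec}), and Lavaurs' theorem on parabolic implosion (\S\ref{transits}).

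\subsection{Strategy}
Let $S$ be the golden mean Siegel disk and let $f$ be a parabolic approximand with $q$ petals. Since $f$ is $O(q^{-2})$-close to the Siegel polynomial, it follows the rotation up to an error $O(r)$ for about $1/r$ iterates, as long as $r^3\gg q^{-2}$. Over $q$ iterates the errors add up to $O(qr^2)$. The choice $r=q^{-3/5}$ satisfies the constraint and makes this sum small. It follows that a continuum of definite size in the filled Julia set cannot stay away from $\bar S$ after $q$ iterates. But $f^q$ is close to the identity on the petals. So the petals accumulate only on $\bar S$.

Next we open the parabolic gate so that the critical point returns to itself. The relevant Fatou coordinates are univalent functions on a fixed model, so the geometry of the return is independent of $q$. If the little filled Julia set has definite area, its preimages have definite density in $S$. The Maximal Inequality then shows that most of $S$ does not escape. This is Theorem \ref{step}(ii), with $a=\frac12\area S$.

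\subsection{Basic terminology and notation}
We write $\D(z,r)$ for a round disk, $\D_r=\D(0,r)$, $\D=\D_1$, and $\Hh$ for the upper half-plane. The \emph{density} of $X$ in $Y$ is $\area(X\cap Y)/\area Y$. The letter $C$, the symbols $O(\cdot)$, $\lesssim$, $\asymp$, and the words \emph{bounded} and \emph{definite} refer to positive constants that are absolute unless stated otherwise. We abbreviate ``quasiconformal'' to ``qc'', and use freely that qc homeomorphisms of $\C$ are quasisymmetric.

\section{Quadratic-like maps}\label{ql}

We use the following standard facts; see \cite{DH2,McM1,McM2}.

\smallskip\noindent
(Q1) \emph{Straightening with bounds.} There is an absolute $K_0$ such that every quadratic-like map $g:U\to V$ with connected Julia set and modulus at least $1$ admits a $K_0$-qc homeomorphism $\phi:\C\to\C$ with
$$\phi(\D_3)\subset U,\qquad g\circ\phi=\phi\circ P_c\ \text{ on }\D_3,\qquad \bar\partial\phi=0\ \text{ a.e. on }K_c.$$
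Here $c\in\MM$ is the straightening of $g$, and $K(g)=\phi(K_c)$. By the area distortion theorem \cite{As},
\begin{equation}\label{astala}
\area K(g)\gtrsim(\area K_c)^{K_0}(\diam K(g))^2 .
\end{equation}

\smallskip\noindent
(Q2) \emph{Families.} Consider a holomorphic family of quadratic-like maps $U_\sigma\to V$ with critical point $0$, defined near a closed Jordan disk of parameters. Suppose that on the boundary of this disk the critical value lies outside $U_\sigma$ and winds once around $0$. Then straightening maps the connectedness locus in the disk homeomorphically onto $\MM$.

\smallskip\noindent
(Q3) If $P_c$ is renormalizable with periods $N'<N$, then $N'$ divides $N$. If $P_c$ is infinitely renormalizable, then $K_c$ has empty interior, and so equals the Julia set.

\smallskip\noindent
(Q4) The set $K_c$, and hence its area, depends upper semicontinuously on $c$. Also $\area K_c\le\pi$. If $|c|\le2$, then $\{|z|>2\}$ is forward invariant and disjoint from $K_c$.

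\section{The Siegel map and its perturbations}

\subsection{The Siegel disk}\label{siegel disk}
For $c(t)=e^{2\pi it}/2-e^{4\pi it}/4$, the map $P_{c(t)}$ has a fixed point of multiplier $e^{2\pi it}$. Put
$$\theta=(\sqrt5-1)/2,\qquad\la=e^{2\pi i\theta},\qquad c_*=c(\theta),\qquad P=P_{c_*}.$$
We have $|\la^j-1|\gtrsim1/j$ for $j\ge1$, and any $L$ consecutive powers of $\la$ are $O(1/L)$-dense in the circle. Throughout, $p/q$ runs through the continued fraction approximands of $\theta$, and $o(1)$ refers to $q\to\infty$. Thus $c(p/q)-c_*=O(q^{-2})$.

By Douady, Ghys, Herman and \'Swi\c{a}tek \cite{D,Sw}, the Siegel disk $S$ of $P$ is a quasidisk with $0\in\partial S$. So there is a qc homeomorphism $h:\C\to\C$ that maps $S$ conformally onto $\D$, with $h(0)=1$ and $h\circ P=\la h$ on $\bar S$. Set
$$g_c=h\circ P_c\circ h^{-1},\qquad\Delta_r=\bar\D_{1+r}.$$

The Julia set of $P$ is locally connected \cite{P}, and its biaccessible points are iterated preimages of $0$ \cite{Z}. We use these two facts only in the next lemma.

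\begin{lem}\label{two points}
If $Y\subset K_{c_*}$ is a continuum with more than one point, then $P^k(Y)$ contains two points of $\bar S$ for some $k\ge1$.
\end{lem}

\begin{proof}
Join two points $x\ne y$ of $Y$ by the regulated arc in $K_{c_*}$ (see \cite{DH1}). If this arc lay in the Julia set, its interior would consist of uncountably many biaccessible points. So it meets a bounded Fatou component $\Omega$. It enters and leaves $\bar\Omega$ at distinct points, each of which equals $x$ or $y$ or separates them in $K_{c_*}$. Both therefore belong to $Y$. Finally, some iterate maps $\bar\Omega$ injectively onto $\bar S$.
\end{proof}

Let $\Gamma=h^{-1}([0,1])$. Since $P$ is even and injective on $\bar S$, the disk $-S$ is disjoint from $\bar S$. For $z\in\Gamma$, quasisymmetry gives $\dist(-z,\bar S)\ge\dist(z,\partial S)\gtrsim|z|$. Hence
\begin{equation}\label{cone}
|w-1|\le C(|w|-1)\qquad\text{for }w\in h(-\Gamma).
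\end{equation}

\subsection{Approximate rotation}

\begin{lem}\label{rotation}
There is $C_0\ge1$ such that if $0<r\le1/C_0$ and $|c-c_*|\le r^3/C_0$, then
$$|g_c^n(w)-\la^nw|\le C_0r\qquad\text{for }w\in\Delta_r,\quad0\le n\le1/(C_0r).$$
\end{lem}

\begin{proof}
Choose $\gamma>0$ so that $|\la^j-1|\ge2R$ whenever $1\le j\le\gamma/R$. Let $R\le1$, $n\le\gamma/R$, $u\in\bar\D$, and $x_j=h^{-1}(\la^ju)$. Pull the disks $W_n=h^{-1}\D(\la^nu,R)$ and $W_n'=h^{-1}\D(\la^nu,R/2)$ back by $P$ along $x_0,\dots,x_n$. We obtain topological disks $W_j\supset W_j'\ni x_j$. As $P$ acts on $\bar S$ by rotation,
$$h(W_j)\cap\bar\D\subset\D(\la^ju,R),\qquad h(W_j')\supset\D(\la^ju,R/2)\cap\bar\D.$$
By the first inclusion, at most one $W_j$ contains the critical point. So the annuli $W_j\setminus\bar W_j'$ have definite modulus. By the second, $\diam h(W_j')\ge R/2$. The Koebe bound $|(h^{-1})'(w)|\gtrsim1-|w|$ on $\D$ then gives $\diam W_j'\gtrsim R^2$ as well. It follows that
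\begin{itemize}
\item $\dist(x_j,\partial W_j)\gtrsim R^2$;
\item for a definite $\gamma'>0$, the set $h^{-1}\bar\D(u,\gamma'R)$ lies within hyperbolic distance $1$ of $x_0$ in $W_0$.
\end{itemize}

Let $|w-u|\le\gamma'R$ and $z_j=P_c^j(h^{-1}w)$, and let $d_j$ be the hyperbolic distance from $z_j$ to $x_j$ in $W_j$. The map $P:W_j\to W_{j+1}$ does not expand hyperbolic distances, and $P_c=P+(c-c_*)$. So, if $|c-c_*|/R^2$ is small and $d_j\le2$, then $z_{j+1}\in W_{j+1}$ and
$$d_{j+1}\le d_j+C|c-c_*|/R^2.$$
If $|c-c_*|/R^3$ is small enough, induction gives $d_j\le2$ for all $j\le n$. In particular $|g_c^n(w)-\la^nu|<R$. Take $R=r/\gamma'$, and let $u$ be the point of $\bar\D$ nearest to $w$.
\end{proof}

\begin{cor}\label{core}
If $c-c_*=O(q^{-2})$, then $g_c^n(w)=\la^nw+o(1)$ and $(g_c^n)'(w)=\la^n+o(1)$, uniformly for $n\le q$ and $w$ in a compact subset of $\D$.
\end{cor}

\begin{proof}
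Apply the lemma $O(qr)$ times with $r=q^{-3/5}$. This is allowed because $q^{-2}=o(r^3)$, and the total error is $O(qr^2)=o(1)$. The Cauchy estimates handle the derivative.
\end{proof}

\subsection{Persistence of continua}
A point of $\Delta_r$ may leave $\Delta_r$ after the time allowed by Lemma \ref{rotation}. A continuum, however, keeps acquiring new points there.

\begin{lem}\label{block}
There are $\eps_0>0$ and $C_1$ with the following property. Let $0<r\le s\le1/C_1$, $|c-c_*|\le r^3/C_1$, and $L=\lfloor1/(C_0s)\rfloor$. Let $X$ be a continuum whose images $X_j=g_c^j(X)$, $0\le j\le L$, have diameter at most $\eps_0$ and avoid $\D_{1/2}$. If $X\cap\Delta_s$ contains two points at angular distance $\ell\ge C_1s$, then $X_L\cap\Delta_r$ contains two points at angular distance at least $\ell-C_1s$.
\end{lem}

\begin{proof}
Let the two points have arguments $t_1$ and $t_2=t_1+\ell$, where $\ell=O(\eps_0)$. Let $C'$ be a large constant and let $t\in[t_1+C's,\,t_2-C's]$. Choose $j<L$ with $\la^je^{it}=1+O(s)$. By Lemma \ref{rotation}, $X_j$ contains two points $w_\pm\in\Delta_{(C_0+1)s}$ with $\pm\arg w_\pm\in[C's/2,\,C\eps_0]$.

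We claim that $X_j$ meets the arc $\Sigma=h(\Gamma\cup-\Gamma)$. Join $w_-$ to $w_+$ by two radial segments and the short arc of $\{|w|=1/2\}$ between them. If $C'$ is large, this path misses $h(-\Gamma)$ by \eqref{cone}, so it crosses $\Sigma$ exactly once. If $X_j$ missed $\Sigma$, we could close the path near $X_j$ to a loop crossing $\Sigma$ once. Such a loop has different winding numbers about the two ends of $\Sigma$. But for small $\eps_0$ and $s$ it lies in a polar rectangle containing neither end. This proves the claim.

Since $P_c$ is even, $g_c(\Sigma)=g_c([0,1])$. So $g_c(x)\in X_{j+1}$ for some $x\in[0,1]$. Apply Lemma \ref{rotation} to $x$, with $r/C_0$ in place of $r$. The point $g_c^{L-j}(x)\in X_L$ is within $r$ of $\la^{L-j}x$. Hence it lies in $\Delta_r$, and its argument is $t+2\pi L\theta+O(s)$. Now take the two extreme values of $t$.
\end{proof}

\begin{prop}\label{persist}
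For a sequence of $q\to\infty$, let $f=P_{c(p/q)}$, let $Y_q\subset K_{c(p/q)}$ be continua with diameters bounded away from zero, and let $n_q\le q$ tend to infinity. If $\diam h(f^jY_q)\le\eps_0$ for $1\le j\le n_q$, then $\dist(f^{n_q}Y_q,\bar S)\to0$.
\end{prop}

\begin{proof}
Otherwise, pass to a subsequence along which this distance is bounded below and $Y_q$ converges to a continuum $Y\subset K_{c_*}$. By Corollary \ref{core}, the sets $X_j=h(f^jY_q)$, $j\le n_q$, avoid any given compact subset of $\D$ for large $q$. So the two points of $P^k(Y)$ given by Lemma \ref{two points} lie on $\partial S$. Let $3\ell$ be the angular distance between their $h$-images, and fix $s>0$ with $C_1s\le\min(\ell,1)$. For large $q$, the set $X_k\cap\Delta_s$ contains two points at angular distance at least $2\ell$.

Put $r=q^{-3/5}$. Apply Lemma \ref{block} once with these $r$ and $s$, and then repeatedly with $s=r$, as long as the time does not exceed $n_q$. The first application costs at most $\ell$ in angular distance. The others cost $O(qr)\cdot O(r)=o(1)$ in total, so the process does not stop early. Hence $X_j$ meets $\Delta_r$ for some $j\le n_q$ with $n_q-j\le1/(C_0r)$. By Lemma \ref{rotation}, $X_{n_q}$ meets $\Delta_{(C_0+1)r}$, a contradiction.
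\end{proof}

\subsection{A criterion for large area}
Let $G_c(r)$ be the set of points whose $P_c$-orbit stays in $h^{-1}(\Delta_r)$. For $m\ge1$ put $s_m=4^{-m}$ and $D_m=h^{-1}\D(1-s_m,s_m/2)$. These are disjoint disks in $S$, and $h$ has bounded distortion on each.

\begin{prop}\label{criterion}
For every $\kappa>0$ there are $m_0$, $r>0$ and a neighborhood of $c_*$ with the following property. If $c$ is in this neighborhood, $0\in G_c(r)$, and $G_c(r)$ has density at least $\kappa$ in each $D_m$, $m\le m_0$, then $\area K_c\ge\frac12\area S$.
\end{prop}

\begin{proof}
For a large constant $C'$ and $s=s_m$, consider the \emph{trap} and its neighborhood
\begin{align*}
W_m&=h^{-1}\{|w-1|\le C's,\ |w|\ge1+s/C'\},\\
W_m'&=h^{-1}\{|w-1|<2C's,\ |w|>1+s/(2C')\}.
\end{align*}
We use only $m_1<m\le m_0$, where $m_1$ is a large absolute constant. Then $W_m'$ is simply connected and $W_m$ has bounded hyperbolic diameter in it. The argument for \eqref{cone} shows that $-D_m\subset W_m$ and $\area D_m\asymp(\diam W_m')^2$. Take $r<s_{m_0}/(2C')$, so that $W_m'$ misses the postcritical set of $P_c$. Take $c$ so close to $c_*$ that Lemma \ref{rotation} applies on all these scales. Put
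$$E_m=\bigcup_{n\ge0}P_c^{-n}\bigl(-(D_m\cap G_c(r))\bigr)\subset K_c.$$
For a point of $E_m$, the last point of its orbit outside $h^{-1}(\Delta_r)$ lies in $-D_m$. So the sets $E_m$ are disjoint.

Let $z\in S\setminus K_c$, and let $w$ be the last point of the $g_c$-orbit of $h(z)$ in $\Delta_s$. By Lemma \ref{rotation}, $|w|=1+O(s)$, and $g_c^j(w)=1+O(s)$ for some $j\ge1$. So the orbit of $z$ enters $W_m$, provided $C'$ was chosen large enough. Pull $W_m'$ back univalently along this orbit. By the Koebe Theorem, $E_m$ has density $\gtrsim\kappa$ in some disk centered at $z$. The Hardy--Littlewood Maximal Inequality gives
$$\area(S\setminus K_c)\le C\kappa^{-1}\area E_m.$$
Summing over $m$, we get $(m_0-m_1)\area(S\setminus K_c)\le C\pi/\kappa$. It remains to take $m_0$ large.
\end{proof}

\section{Parabolic approximands}

\subsection{The immediate basin}\label{basin}
Let $f=P_{c(p/q)}$ and let $\alpha$ be its parabolic fixed point. We recall its standard structure \cite{DH1,Sh}. The immediate basin consists of $q$ components $f^j(B)$, $0\le j<q$, where $0\in B$. There is a conformal map $\psi:\Hh\to B$, continuous up to the boundary, with $\psi(i)=0$, $\psi(\infty)=\alpha$, and
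$$f^q\circ\psi=\psi\circ b,\qquad b(u)=u-1/u.$$
The model $b$ does not depend on $q$. It maps the part of the quadrant $Q=\{\Re u<0<\Im u\}$ outside $\bar\D$ conformally onto $Q$. We write $b^{-1}:Q\to Q$ for the inverse.

Let $\Phi:\Hh\to\C$ be the attracting Fatou coordinate of $b$ with $\Phi(i)=0$. It has a simple critical point at $i$. It also has a univalent inverse branch $\Lambda$ on $\C\setminus(-\infty,0]$, with
$$\Lambda(\zeta+1)=b(\Lambda(\zeta)),\qquad\Lambda(\nu)=b^\nu(i)\ \ (\nu\ge1),\qquad\Lambda(\Hh)\subset Q.$$

\subsection{Control of the flower}
Let $H_M\subset\Hh$ be the set of points that $b$ moves by hyperbolic distance at most $M$. Our \emph{flower} is
$$T_M=\bigcup_{0\le j<q}f^j(\psi(H_M)).$$
By the Schwarz Lemma, $T_M$ is forward invariant, and $f^q$ moves its points by at most $M$ in the hyperbolic metric of the basin. The displacement $d$ of $u$ under $b$ satisfies $2\sinh(d/2)=1/(\Im u\,\sqrt{1+|u|^2})$. So $H_M$ contains the vertical ray above each of its points, and every point of $T_M$ is joined to $\alpha$ by a path in $T_M$.

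\begin{lem}\label{slow}
For fixed $M$, $\sup_{T_M}|f^q-\id|\to0$ as $q\to\infty$.
\end{lem}

\begin{proof}
By the Koebe Theorem, it suffices to show that the inradii of the $f^j(B)$ tend to zero. Otherwise, some disk $D$ lies in one of these components for infinitely many $q$. Then $D\subset K_{c_*}$, so $P$ eventually maps $D$ into $S$, and $P^k(D)\cap P^l(D)\ne\emptyset$ for some $k<l$. The same then holds for $f$ when $q$ is large. This is impossible once $q>l-k$.
\end{proof}

\begin{prop}\label{flower}
For fixed $M$, $\sup_{z\in T_M}\dist(z,\bar S)\to0$ as $q\to\infty$.
\end{prop}

\begin{proof}
Suppose that points $x_q\in T_M$ tend to $x\notin\bar S$ along a subsequence. The postcritical set of $P$ lies in $\bar S$. So all inverse branches of all iterates of $P$ are defined and uniformly bounded on a fixed disk around $x$. Hence there is $\eps>0$ such that $D=\bar\D(x,2\eps)$ misses $\bar S$, and all components of all $P^{-n}(D)$, $n\ge0$, have $h$-images of diameter less than $\eps_0$.

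Let $Y_q\subset T_M$ be a path of diameter $\eps$ starting at $x_q$. By Lemma \ref{slow}, $f^q(Y_q)\subset D$ for large $q$. Let $j_q$ be the last $j\le q$ with $\diam h(f^jY_q)\ge\eps_0$, or $0$ if there is none. Then $q-j_q\to\infty$. Indeed, if $q-j_q=n$ along a subsequence, any limit of the continua $f^{j_q}Y_q$ would contradict the choice of $\eps$. Proposition \ref{persist}, applied to these continua with $n_q=q-j_q$, gives $\dist(f^qY_q,\bar S)\to0$. This contradicts $f^q(Y_q)\subset D$.
\end{proof}

\subsection{Speed inside the Siegel disk}\label{speed sec}
Put $c_\eps=c(p/q+\eps)$, and let $\alpha_\eps$ be the continuation of $\alpha$. We quote one consequence of the Yoccoz inequality \cite[Proposition 2 of the arXiv version]{BC1}:
\begin{equation}\label{yoccoz}
P_{c_\eps}^q\text{ has no multiple fixed point for }\eps\in\C,\ 0<|\eps|<q^{-3}.
\end{equation}
For $\eps=0$ the only multiple fixed point is $\alpha$, where $f^q(z)=z+A(z-\alpha)^{q+1}+\cdots$ with $A\ne0$. Let $g=g_{c(p/q)}$ and $v=g^q-\id$.

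\begin{lem}\label{speed}
On compact subsets of $\D$, the function $v$ is exponentially small in $q$. On compact subsets of $\D\setminus\{0\}$, it has no zeros for large $q$, and $v'/v=q\,(1/w+o(1))$.
\end{lem}

\begin{proof}
By Corollary \ref{core}, $v\to0$ locally uniformly in $\D$. It has a zero of order $q+1$ at $h(\alpha)=o(1)$. The Schwarz Lemma gives the first assertion.

\emph{The coefficient $A$.} For small $\eps\ne0$, the point $\alpha$ splits into $\alpha_\eps$ and $q$ other fixed points $z_j$ of $P_{c_\eps}^q$. By \eqref{yoccoz}, the product $\Pi(\eps)=\prod(z_j-\alpha_\eps)$ extends holomorphically to $|\eps|<q^{-3}$, where $|\Pi|\le4^q$. The function $(P_{c_\eps}^q(z)-z)/(z-\alpha_\eps)$ equals $e^{2\pi iq\eps}-1$ at $z=\alpha_\eps$. Hence $|\Pi'(0)|=2\pi q/|A|$, and the Schwarz Lemma gives $|A|\ge4^{-q}q^{-2}$.

\emph{Zeros of $v$.} Put $\xi=h'\circ h^{-1}$ on $\D$. For $c=c_\eps$, the chain rule, Corollary \ref{core} and equidistribution give
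$$\partial_cg_c^q(w)=\sum_{j=1}^q(g_c^{q-j})'(g_c^jw)\,\xi(g_c^jw)=\sum_{j=1}^q\la^{-j}\xi(\la^jw)+o(q)=q\,(\xi'(0)w+o(1)).$$
Fix $\delta\in(0,1)$ and integrate from $0$ to $\eps=\delta q^{-3}$. Since $v$ is exponentially small, $(g_{c_\eps}^q-\id)/(q\eps)$ converges locally uniformly to a constant multiple of $w$. The multiplier of $\alpha_\eps$ shows that the constant is $2\pi i$. By Hurwitz's Theorem, for large $q$ no fixed point of $P_{c_\eps}^q$ other than $\alpha_\eps$ lies in a given compact subset of $S$.

Now suppose that, for infinitely many $q$, the map $f^q$ has a fixed point other than $\alpha$ in a given compact subset of $S$. By \eqref{yoccoz}, this point continues holomorphically over $|\eps|<q^{-3}$, staying in $\bar\D_2$ and distinct from $\alpha_\eps$. By the Schwarz Lemma, it has moved by at most $4\delta$ at $\eps=\delta q^{-3}$. For small $\delta$ this is a contradiction.

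\emph{Conclusion.} On any compact subset of $\D$, the functions
$$u_q(w)=q^{-1}\log\bigl|v(w)/(w-h(\alpha))^{q+1}\bigr|$$
are thus eventually harmonic and bounded above. They are bounded below at $h(\alpha)$ by the estimate on $A$. So they form a precompact family. Since $g$ commutes with $g^q$,
$$v(g(w))=g(w+v(w))-g(w)=(\la+o(1))\,v(w).$$
Hence every limit of the $u_q$ is invariant under the rotation by $\la$, and so is constant. Therefore $\nabla u_q\to0$, which is the last assertion.
\end{proof}

\subsection{Size of the petals}

\begin{lem}\label{spread}
Given $m_0$ and $R_0$, for all large $q$ there are finitely many disks $\D(\nu,R)$ with $\nu\in\N$ and $R_0\le R\le\nu/2$, and a neighborhood of $c(p/q)$, with the following property. Let $c$ be in this neighborhood, and let $G$ be a measurable set with $P_c(G)\subset G$. If $(\psi\circ\Lambda)^{-1}(G)$ has density at least $\kappa$ in each of these disks, then $G$ has density at least $\kappa/C$ in each $D_m$, $m\le m_0$. The constant $C$ is absolute.
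\end{lem}

\begin{proof}
The orbit $w_\nu=h(f^{q\nu}(0))$ goes from $1$ to $h(\alpha)$. Its steps are $o(1)$ by Lemma \ref{slow}. So any step that ends in a given compact subset of $\D$ is exponentially small.

Let $\rho$ range over a compact subset of $(1/2,1)$, and let $\nu$ be the first index with $|w_\nu|\le\rho$. Then $|w_\nu|=\rho+o(1/q)$. Put $d=|v(w_\nu)|$. By Lemma \ref{speed}, $|v|\le e^3d$ on $\D(w_\nu,1/q)$. After its last entry into this disk before time $\nu$, the orbit covers a distance at least $1/(2q)$ in steps of size at most $e^3d$. Hence $\nu\gtrsim1/(qd)$.

Put $R=\gamma/(qd)$ with a small absolute $\gamma$. Then $R\le\nu/2$, and $R\to\infty$ as $q\to\infty$. The map $\psi\circ\Lambda$ is univalent on $\D(\nu,\nu)$, and $h\circ\psi\circ\Lambda$ sends $\nu$ and $\nu+1$ to points at distance $d$. By the Koebe Theorem, $h\circ\psi\circ\Lambda$ maps $\D(\nu,R)$, with bounded distortion, onto a domain $\Omega_\rho\Subset h(B)$ of area $\asymp q^{-2}$ contained in $\D(w_\nu,1/(2q))$.

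Let $s=s_m$, and take $\asymp sq$ radii $\rho$, spaced by $2/q$, with $|\rho-(1-s)|\le s/8$. By Corollary \ref{core}, the maps $g_c^j$, $0\le j<q$, are $C^1$-close to rotations on a disk containing all the $\Omega_\rho$. In particular they are injective there. For each $\rho$, there are $\asymp sq$ values of $j$ with $g_c^j(\Omega_\rho)\subset h(D_m)$. For $c=c(p/q)$, the closures of these images for distinct $j$ lie in distinct components $h(f^jB)$. So all the images are disjoint for nearby $c$. There are $\asymp s^2q^2$ of them, and $h(G)$ occupies area $\gtrsim\kappa q^{-2}$ in each.
\end{proof}

\section{Construction of an example}

\subsection{Outline}
We prove Theorem \ref{step} with $a=\frac12\area S$. Given $\mu$, we first choose a return of the critical point in the model. This fixes a bound $M$ for the flower and a density $\kappa$. Proposition \ref{criterion} then provides $m_0$ and $r$. Next we take $q$ large, and last of all the time $n$ spent in the parabolic gate.

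\subsection{Repelling coordinates}\label{coords}
Let $\Theta:Q\to\Hh$ be the repelling Fatou coordinate of $b$. It is univalent, satisfies $\Theta\circ b^{-1}=\Theta-1$, and extends analytically to the negative real axis with real values. Moreover, $\Theta(Q)+\Z=\Hh$, and $\Theta^{-1}$ extends to a holomorphic map $\Hh\to\Hh$ that semiconjugates $\zeta\mapsto\zeta+1$ to $b$. By the Schwarz Lemma,
\begin{equation}\label{height}
\Im\Theta(u)\ge\delta\quad\Longrightarrow\quad u\in H_{1/\delta}.
\end{equation}

\begin{lem}\label{high}
We have $\Im\Theta>0.4$ on $\Lambda(\Hh)$ and at the point $e^{5\pi i/6}\in b^{-1}\{i\}$.
\end{lem}

\begin{proof}
In the variable $y=u^2$, the map $b$ becomes $y\mapsto y-2+1/y=(y-1)^2/y$. Along a backward orbit in $Q$ we have $\Re y\to+\infty$ and $\Theta=-y/2-\frac14\log y+o(1)$, up to a real constant. The map multiplies $\Im y$ by $1-|y|^{-2}$, so $|\Im y|$ increases along such an orbit and stays bounded. Hence $\Im\Theta\ge|\Im y|/2$ on $Q$. At $e^{5\pi i/6}$ this bound is $\sqrt3/4>0.4$.

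For $\zeta\in\Hh$, the two-sided orbit $u_n=\Lambda(\zeta+n)$ lies in $Q$, hence outside $\bar\D$. So $|y_n|>1$ and $|y_n-1|^2=|y_ny_{n+1}|>1$. The numbers $\Re y_n$ go from $+\infty$ to $-\infty$, and drop by less than $2$ at each step while positive. So $\Re y_n\in[-1/2,3/2]$ for some $n$, and then $|\Im y_n|\ge\sqrt3/2$. Finally, $\Im\Theta$ is constant along the orbit.
\end{proof}

For $u\in Q$, the points $\psi(b^{-j}u)$ tend to $\alpha$ within one repelling petal of $f$. This petal is adjacent to $B$, because the external rays landing at $\alpha$ separate the components of the immediate basin. Let $\Psi:\C\to\C$ be its Fatou parametrization, with $\Psi(\zeta+1)=f^q(\Psi(\zeta))$. The repelling coordinate of $f$, read in the model, is a univalent map $F:Q\to\C$ with
$$\Psi\circ F=\psi,\qquad F\circ b^{-1}=F-1.$$
So $F=\iota\circ\Theta$, where $\iota:\Hh\to\C$ is univalent and commutes with $\zeta\mapsto\zeta+1$.

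In the variable $w=e^{2\pi i\zeta}$, any such map $\iota$ becomes a univalent function on $\D$ that fixes $0$. By the Koebe Theorems,
\begin{equation}\label{koebe}
|\iota'|\asymp1\ \text{ and }\ \iota(\zeta)-\zeta\text{ has bounded oscillation on }\{\Im\zeta\ge\delta\},
\end{equation}
with constants depending only on $\delta$. Normalize $\Psi$ so that $\iota(\zeta)-\zeta\to0$ as $\Im\zeta\to\infty$. Then
$$\frac{|w|}{(1+|w|)^2}\le|e^{2\pi i\iota(\zeta)}|\le\frac{|w|}{(1-|w|)^2}.$$
The upper bound is below $1/10$ for $\Im\zeta\ge0.4$, and the lower bound is above $1/5$ for $\Im\zeta\le0.1$. As $(\log2)/2\pi>0.1$, we obtain
\begin{equation}\label{gap}
\Im F(u)>\Im F(u')+0.1\quad\text{if }\Im\Theta(u)\ge0.4\text{ and }\Im\Theta(u')\le0.1.
\end{equation}
Normalized univalent functions form a compact family. From now on we restrict $q$ to a subsequence along which $F$ converges to a univalent map $F_\infty$.

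Near $i$ we use a local coordinate $x$ with $\Phi=x^2$, and we put $V_t=\{|x|<t\}$. Fix $t>0$ so small that
\begin{itemize}
\item $\bar V_{4t}$ lies in $\Hh\cap\D_2$ and is disjoint from all its forward images under $b$;
\item the inverse branch $\beta_1$ of $b$ with $\beta_1(i)=e^{5\pi i/6}$ maps $V_{4t}$ into the part of $Q$ where $\Im\Theta>0.4$.
\end{itemize}

\begin{lem}\label{deep}
For every $\eta>0$ there is a univalent inverse branch $\beta:V_{4t}\to Q$ of some iterate $b^k$, with relatively compact image, such that $\Im\Theta\circ\beta<0.1$ and $\diam F(\beta V_{4t})<\eta$ for all large $q$.
\end{lem}

\begin{proof}
Being univalent, $F_\infty$ has a finite nontangential limit at almost every point of the negative real axis. Choose such a point $u_0$ whose orbit does not hit $\infty$. Since $|b(u)|=|u|-1/|u|$ for real $u$ with $|u|>1$, this orbit visits $[-1,1]$ infinitely often. The rational map $b$ has no postcritical points in $\D_2$. So at each visit $\D_2$ pulls back along the orbit by a univalent, real-symmetric branch. These branches tend to the constant $u_0$, because $u_0$ lies in the Julia set of $b$. By the Koebe Theorem, the images of $\bar V_{4t}$ tend to $u_0$ nontangentially. Any sufficiently late branch will do.
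\end{proof}

Given $\mu$, fix $\eta<t^2$ with $\frac1{2\pi}\log(2t/\sqrt\eta)\ge\max(\mu,1)$. Fix $\beta$ and $k$ as in the lemma, and put $\omega=F\circ\beta$. Until the end of \S\ref{landing}, constants may depend on these choices, but not on $q$. By \eqref{koebe}, in the coordinate $x$ we have $|\omega|=O(1)$ and $|\omega'|\asymp1$ on $V_{3t}$.

\subsection{Transits}\label{transits}
We recall the basic theorem on parabolic implosion; see \cite{La}, \cite{Sh}, and the account in \cite[\S2]{K}.

\begin{thm}[Lavaurs]\label{lavaurs}
Fix $q$. Let $B'$ be either of the two components of the immediate basin adjacent to the repelling petal of $\Psi$, and let $\Phi'$ be a Fatou coordinate for $f^q$ on $B'$. There are parameters $c_n(\sigma)\to c(p/q)$, univalent in $\sigma$ on any given disk for large $n$, such that for every $l\in\Z$
$$P_{c_n(\sigma)}^{q(n+l)}\to\Psi\circ(\Phi'+\sigma+l)\quad\text{as }n\to\infty,$$
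locally uniformly in $(z,\sigma)\in B'\times\C$. For $(z,\sigma)$ in a compact set, the corresponding orbit segments lie in any prescribed neighborhood of $\alpha$, except for a bounded number of initial and final points.
\end{thm}

We take for $B'$ the component \emph{other than} $B$. Then $B'=f^e(B)$, where $0<e<q$ and $ep\equiv\pm1\pmod q$. In particular $e$ is coprime to $q$. Normalize $\Phi'$ by $\Phi'\circ f^e\circ\psi=\Phi$. If $u\in\Hh$, $u'\in Q$ and $\Phi(u)+\sigma+l=F(u')$, then
$$P_{c_n(\sigma)}^{e+q(n+l)}(\psi(u))\to\psi(u').$$
We call this a \emph{transit} from $u$ to $u'$. Its intermediate points accumulate only on $\alpha$, on the forward $f$-orbit of $\psi(u)$, and on the backward $f$-orbit of $\psi(u')$ through the points $\psi(b^{-j}u')$.

All our transits will start in $V_{4t}\cup\Lambda(\Hh)$ and end in $\beta(V_{4t})\cup\beta_1(V_{4t})\cup\Lambda(\Hh)$. By \eqref{height} and Lemma \ref{high}, there is an $M$ independent of $q$ such that they accumulate only on $T_M\cup\{\alpha\}$.

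\subsection{Quadratic-like renormalization}\label{family}
Let $\sigma\in\omega(\bar V_t)$, $c=c_n(\sigma)$, and $N=e+q(n+k)$. Identify $V_{4t}$ with its $\psi$-image and use the coordinate $x$. A transit to $\beta(V_{4t})$, followed by $qk$ iterates, shows that as $n\to\infty$
$$P_c^N(x)\to\omega^{-1}(x^2+\sigma)\quad\text{uniformly on }\{x:x^2+\sigma\in\omega(\bar V_{3t})\}\subset V_{\sqrt\eta}.$$
The limit is a double covering of $\bar V_{3t}$ with critical value $\omega^{-1}(\sigma)\in\bar V_t$. So for large $n$ we get a holomorphic family of quadratic-like maps
$$P_c^N:U_\sigma\to V:=\psi(V_{2t}),\qquad U_\sigma\subset\psi(V_{\sqrt\eta}),$$
of modulus at least $\max(\mu,1)$. Note that $V\subset B\subset\D_2$. As $\sigma$ goes around $\omega(\partial V_t)$, the critical value stays near $\partial V_t$ and winds once around $0$. By (Q2), the connectedness locus of the family is a Mandelbrot copy $\MM'$, and $\chi:\MM'\to\MM$ is a homeomorphism.

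The set $\psi(\bar V_{3t})$ is disjoint from $\alpha$ and from its own forward and backward images under $f$. By the description of transits, $P_c^j(U_\sigma)\cap V=\emptyset$ for $0<j<N$, once $n$ is large. Hence the little Julia sets are disjoint. By Dirichlet's theorem, $N=e+q(n+k)$ is prime for infinitely many $n$, and we consider only those $n$. By (Q3), $N$ is then the least period of renormalization. So $\MM'$ is a maximal primitive copy, and Theorem \ref{step}(i) holds.

Let $c\in\MM'$ and let $K'$ be the little filled Julia set. It contains $0$ and a fixed point whose multiplier has modulus at least $1$. At this fixed point $|x|\gtrsim1$, because the derivative of the limit map is $O(|x|)$. So $\diam K'\gtrsim1$ in the coordinate $x$. By \eqref{astala},
\begin{equation}\label{little}
\area K_{\chi(c)}\ge a\quad\Longrightarrow\quad\area K'\gtrsim1\ \text{ in the coordinate }x.
\end{equation}

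\subsection{Landing in the little Julia set}\label{landing}
Consider the univalent maps
$$\tau=F\circ\Lambda-\sigma:\Hh\to\C,\qquad\omega_1=F\circ\beta_1-\sigma:V_{4t}\to\C.$$
By Lemmas \ref{high} and \ref{deep} and by \eqref{gap}, both take values in $\{\Im\zeta>0.1\}$. The map $\tau$ commutes with $\zeta\mapsto\zeta+1$. The Schwarz Lemma in the variable $e^{2\pi i\zeta}$, together with \eqref{koebe} and the bound $\sigma=O(1)$, gives
$$\Im\zeta+0.1\le\Im\tau(\zeta)\le\Im\zeta+C\qquad\text{for }\Im\zeta\ge0.1.$$
By \eqref{koebe} applied to $\tau^j$, we also have $|(\tau^j)'|\asymp1$ there, uniformly in $j$. So the maps
$$\omega_{j,l}=\tau^j\circ\omega_1+l,\qquad j\ge0,\ l\in\Z,$$
have derivative $\asymp1$ on $V_{3t}$, and every point of $\Hh$ is within bounded distance of one of the domains $\omega_{j,l}(V_{3t})$.

By definition, there is a transit from $\Lambda(\tau(\zeta)+l)$ to $\Lambda(\zeta)$, and one from $\Lambda(\omega_1(u)+l)$ to $\beta_1(u)$. So $j+1$ transits, followed by $q$ iterates, carry $\Lambda(\omega_{j,l}(u))$ to $u$. Thus, for given $q,j,l$ and large $n$, an iterate of $P_c$ composed with $\psi\circ\Lambda\circ\omega_{j,l}$ is as close as we like to $\psi$ on $V_{3t}$, uniformly in $\sigma$. The intermediate orbits stay as close as we like to $T_M\cup\{\alpha\}$, and so does the whole orbit of $K'$.

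\begin{proof}[Proof of Theorem \ref{step}]
Only (ii) remains. Let $c\in\MM'$ with $\area K_{\chi(c)}\ge a$. By \eqref{little}, for given $j,l$ and large $n$, the domain $\omega_{j,l}(V_{3t})$ contains a set of definite area whose $\psi\circ\Lambda$-image lands in $K'$ as just described. Hence there are $R_0$ and $\kappa_0>0$, independent of $q$, with the following property: in any given disk $\D(\nu,R)$ with $\nu$ real and $R\ge R_0$, finitely many of these sets together have density at least $\kappa_0$, once $n$ is large.

Apply Proposition \ref{criterion} with $\kappa=\kappa_0/C$, where $C$ is the constant of Lemma \ref{spread}. This gives $m_0$, $r$ and a neighborhood of $c_*$. Fix $q$ so large that $c(p/q)$ is in this neighborhood, that Lemma \ref{spread} applies, and that $T_M\cup\{\alpha\}\subset h^{-1}(\Delta_{r/2})$. The last condition can be met by Proposition \ref{flower}.

Lemma \ref{spread} involves finitely many disks, hence finitely many pairs $(j,l)$. For all large $n$, uniformly in $c\in\MM'$, the set $G_c(r)$ therefore contains $K'$ and the corresponding preimages of $K'$. So $0\in G_c(r)$, and $G_c(r)$ has density at least $\kappa$ in each $D_m$, $m\le m_0$. Proposition \ref{criterion} gives $\area K_c\ge a$.
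\end{proof}

\subsection{A priori bounds}\label{bounds}
Take a large $\mu\ge K_0$, and let $\MM_1,\MM_2$ be two copies from Theorem \ref{step}, with distinct prime periods $N_1,N_2$. Let $\mathcal C$ be the set of $c$ such that $c_n:=\chi^n(c)\in\MM_1\cup\MM_2$ for all $n\ge0$. Each $c\in\mathcal C$ has an itinerary in $\{1,2\}^{\N}$. Let $p_n$ be the product of its first $n$ periods.

We construct $K_0$-qc homeomorphisms $\phi_n$ of $\C$, fixing $0$ and conformal almost everywhere on $K_{c_n}$, such that
$$P_c^{p_n}\circ\phi_n=\phi_n\circ P_{c_n}\quad\text{on }\D_3.$$
Start with $\phi_0=\id$. Given $\phi_n$, let $U\to V$ be the renormalization of $P_{c_n}$ from Theorem \ref{step}. The orbit of $U$ up to its return stays in $\bar\D_2$, by (Q4). So $P_c^{p_{n+1}}:\phi_n(U)\to\phi_n(V)$ is quadratic-like, has straightening $c_{n+1}$, and has modulus at least $\mu/K_0\ge1$. Now (Q1) provides $\phi_{n+1}$, with $\phi_{n+1}(\D_3)\subset\phi_n(U)$.

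In particular, every $P_c$ with $c\in\mathcal C$ is a Feigenbaum map.

\subsection{Positive area}

\begin{proof}[Proof of Theorem \ref{main}]
Fix any itinerary. Pull the parameter $0$ back $n$ times by the corresponding inverse branches of $\chi$, to get a parameter $c^{(n)}$. Since $\area K_0=\pi>a$, Theorem \ref{step}(ii) gives $\area K_{c^{(n)}}\ge a$ for all $n$. The parameters that follow the itinerary for a given number of steps form a compact set. So any limit $c$ of the $c^{(n)}$ lies in $\mathcal C$ and has this itinerary. By (Q4) and (Q3), the Julia set of $P_c$ has area at least $a$. A constant itinerary gives the theorem.
\end{proof}

\subsection{Hausdorff dimension in the parameter plane}

\begin{proof}[Proof of Theorem \ref{dim}]
We have just seen that every itinerary is realized by a parameter in $\mathcal C$ with Julia set of positive area. So it suffices to find $\delta\in(0,1)$ such that any $c,c'\in\mathcal C$ with $|c-c'|\le\delta^n$ share their first $n$ symbols. Indeed, the itinerary map is then H\"older, and the dimension is at least $\log2/\log(1/\delta)$. Constants below may depend on $\MM_1$ and $\MM_2$.

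Fix $c\in\mathcal C$ and put $d_n=\diam\phi_n(\D_3)$. The little Julia sets have definite diameter over $\MM_1\cup\MM_2$, so $d_{n+1}\gtrsim d_n$. Let $r_n$ be the largest radius such that
$$|P_{c'}^{p_n}-P_c^{p_n}|\le d_n\ \text{ on }\phi_n(\D_3)\quad\text{whenever }|c'-c|<r_n.$$
Thus $r_0=6$. By the Schwarz Lemma, the difference is at most $\delta d_n$ when $|c'-c|\le\delta r_n$. By quasisymmetry and the Cauchy estimates, $P_c^{p_n}$ has bounded derivative on the $(d_n/C)$-neighborhood of $\phi_n(\bar\D_2)$, and this neighborhood lies in $\phi_n(\D_3)$. Hence, if $\delta$ is small and $|c'-c|\le\delta r_n$, any $P_c^{p_n}$-orbit of length at most $\max(N_1,N_2)$ in $\phi_n(\bar\D_2)$ is followed within $C\delta d_n$ by the $P_{c'}^{p_n}$-orbit of the same point.

Apply this first to the points of $\phi_{n+1}(\D_3)$. For a fixed small $\delta$ we get $r_{n+1}\ge\delta r_n$, so $r_n\ge\delta^n$.

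Then apply it to the critical point. Put $z_j=P_c^{p_nN_j}(0)$ for $j=1,2$, and suppose that $c_n\in\MM_1$. Since $N_1$ does not divide $N_2$, Theorem \ref{step}(i) gives $z_1\in\phi_n(U)$ and $z_2\notin\phi_n(V)$. As $\mu/K_0$ is large,
$$|z_1|\le|z_2|/2,\qquad|z_2|\gtrsim d_n.$$
If $c_n\in\MM_2$, the indices are exchanged. For small $\delta$, the order of $|z_1|$ and $|z_2|$ is therefore unchanged when $c$ is replaced by $c'$ with $|c'-c|\le\delta^{n+1}$. If such a $c'\in\mathcal C$ shares the first $n$ symbols with $c$, it has the same $p_n$, and so it shares the next symbol as well. Induction completes the proof.
\end{proof}

\end{document}
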